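\documentclass[11pt]{amsart}
\usepackage{amssymb,mathrsfs}
\usepackage[margin=2.5cm]{geometry}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\Ad}{\mathbb{A}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calI}{\mathcal{I}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calR}{\mathcal{R}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\height}{\operatorname{ht}}
\newcommand{\sprod}[2]{\langle #1,#2\rangle}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\newtheorem{lemma}{Lemma}[section]
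\newtheorem*{theorem*}{Theorem}
\numberwithin{equation}{section}

\title[Relative kernels and sup-norms in the level aspect]{Relative Brooks--Lindenstrauss kernels on affine buildings, with an application to sup-norms in the level aspect}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct kernels on affine buildings which amplify a prescribed unitary parameter and stay small along an arbitrary proper reductive subgroup. We use them to solve the sup-norm problem in the level aspect for compact arithmetic quotients of every type: Hecke--Maass forms of bounded eigenvalue on a congruence cover of degree $V$ are $O(V^{1/2-\delta})$.
\end{abstract}

\maketitle

\section*{Introduction}

The sup-norm problem asks how large an automorphic form can be at a single point. Consider a congruence cover of degree $V$ of a fixed compact arithmetic locally symmetric space, and a Laplace eigenfunction $\phi$ of bounded eigenvalue, of norm one for the invariant probability measure. Local analysis gives $\|\phi\|_\infty\ll V^{1/2}$, which is the size $\phi$ would have if it lived on one unit ball. The problem in the \emph{level aspect} is to lower the exponent $1/2$ when $\phi$ is also a Hecke eigenfunction. It is the counterpart of the eigenvalue problem of H.~Iwaniec and P.~Sarnak \cite{IS,Sarnak}.

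For forms of $\mathrm{GL}_2$ much is known. The first saving, for the non-compact modular curves, is due to V.~Blomer and R.~Holowinsky \cite{BH}; see also \cite{HT,KNS}. Compact quotients were treated by N.~Templier \cite{Templier}, by V.~Blomer and Ph.~Michel \cite{BMi}, and for arbitrary quaternion orders by A.~Saha \cite{Saha}. In higher rank, Y.~Hu \cite{Hu} handled minimal vectors on $\mathrm{PGL}_n$. R.~Toma handled orders in division algebras of prime degree, certain Eichler-type orders in odd degree \cite{Toma1}, and newforms of prime level on $\mathrm{PGL}_n$, for composite $n$ under GRH \cite{Toma2}. We are not aware of a power saving for compact quotients outside type $A$.

The obstacle is the following. The Hecke correspondences which bring a point back near itself lie in an algebraic subgroup $H$, and the usual amplifier wins only if $H$ is \emph{weakly small} in the sense of S.~Marshall \cite{Marshall}. In the level aspect large subgroups cannot be avoided: the stabilizer of a vector modulo $N$ in $\mathrm{Spin}_{n+1}$ leads to $H=\mathrm{Spin}_n$. Recently A.~de~Faveri and Z.~Shem-Tov \cite{dFS} amplified past one such subgroup, for Pitale lifts on hyperbolic $4$-manifolds. Our first result does so for all reductive subgroups and all unitary parameters.

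To state it we need some terminology; see Section \ref{s:analysis} for details. A \emph{standard pair} at $p$ consists of a split semisimple group over $\ZZ_p$, a proper closed split connected reductive subgroup, and split maximal tori $T_H\subset T$. Its \emph{type} is given by the two root data and the inclusion of cocharacter lattices. Write $H_p\subset G_p$ for the groups of $\QQ_p$-points and $K_p$ for the $\ZZ_p$-points of the larger group. A kernel is a compactly supported bi-$K_p$-invariant function $k$ on $G_p$, and $\widehat k(z)$ is its Gelfand--Fourier transform at the parameter $z$. For a parameter $\zeta$ of $H_p$, let $m_\zeta(k)$ be the transform at $\zeta$ of the restriction $k|_{H_p}$.

\begin{maintheorem}\label{th:kernel}
For each type there is a constant $D$ with the following property. Given a standard pair of this type at a prime $p\geqslant D$, and unitary parameters $z$ of $G_p$ and $\zeta$ of $H_p$, there is a kernel $k$ such that
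\begin{enumerate}
\item[(i)] $k$ is supported on the double cosets $K_p\nu(p)K_p$ with $\|\nu\|\leqslant D$;
\item[(ii)] $\widehat k(z)=1$;
\item[(iii)] $m_\zeta(k)=0$ and $|m_\zeta(k*k^\star)|\leqslant D$.
\end{enumerate}
\end{maintheorem}

Kernels which are large at one given parameter, tempered or not, and geometrically small go back to S.~Brooks and E.~Lindenstrauss for trees \cite{BL} and to Z.~Shem-Tov in type $A$ \cite{ShemTov}. J.-Ph.~Anker, B.~R\'emy and B.~Trojan \cite{ART} constructed them in every reduced type. Their idea is to work on the Fourier side with solutions of a multitemporal wave equation, whose time variable is a coweight, and to single out the Weyl group elements of maximal growth. We seek such kernels for two buildings at once. Our proof also isolates dominant terms, and uses exponential polynomials, called waves below, which solve similar equations. If Theorem \ref{th:kernel} failed, then in the limit $p\to\infty$ a wave attached to $z$ would agree at all positive times with a superposition of waves attached to $\zeta$. Running the waves backwards forces a relation between $z$ and $\zeta$, and this relation contradicts the unitarity of $\zeta$.

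Let now $\bG\subset\mathrm{SL}_n$ be a simply connected semisimple group which is anisotropic over $\QQ$, so that $[\bG]=\bG(\QQ)\backslash\bG(\Ad)$ is compact. Groups over number fields are included by restriction of scalars. Put $K_0=\prod_p\bG(\ZZ_p)$, and fix $N_0$ such that $\bG$ has good reduction at all $p\nmid N_0$. Let $K=\prod_pK_p$ be an open subgroup of $K_0$, with no condition on the factors $K_p$. Its \emph{level} is the least $N$ such that $K$ contains the kernel of reduction modulo $N$. A \emph{Hecke eigenfunction} for $K$ is a right $K$-invariant $\phi\in L^2([\bG])$ which is an eigenfunction of the spherical Hecke algebra at every $p\nmid N_0N$. We normalize $\|\phi\|_2=1$ for the invariant probability measure, and write $\mu_\phi(S)$ for the integral of $|\phi|^2$ over the image in $[\bG]$ of a set $S\subset\bG(\Ad)$.

\begin{maintheorem}\label{th:mass}
There is $\delta>0$, depending only on $\bG$, such that for every compact $U_0\subset\bG(\RR)$, every $K$ of level $N$, every Hecke eigenfunction $\phi$ for $K$ and every $x\in\bG(\Ad)$,
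\[
\mu_\phi(xU_0K)\ll N^{-\delta}.
\]
The implied constant depends only on $\bG$, $N_0$ and $U_0$.
\end{maintheorem}

Nothing is assumed at the Archimedean place, so Theorem \ref{th:mass} applies equally to holomorphic and cohomological forms of any weight. For Maass forms it has the following consequence. Here $d$ and $r$ are the dimension and the rank of the symmetric space of $\bG(\RR)$, and $V=[K_0:K]$.

\begin{maincorollary}\label{cor:sup}
There is $\delta'>0$, depending only on $\bG$, such that every Hecke--Maass form $\phi$ for $K$ with Laplace eigenvalue $\lambda$ satisfies
\[
\|\phi\|_\infty\ll(1+\lambda)^{(d-r)/4}\,V^{1/2-\delta'}.
\]
\end{maincorollary}

When $\bG(\RR)$ is compact, these forms are functions on the vertices of finite quotients of Bruhat--Tits buildings, and the corollary says that a Hecke eigenvector of $\ell^2$-norm one has entries $O(V^{-\delta'})$. For eigenvectors of general regular graphs of logarithmic girth only a logarithmic saving holds \cite{BL,GS}.

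The proof of Theorem \ref{th:mass} has three steps.
\begin{itemize}
\item[$\bullet$] \textbf{Linearization.} By the approximation principle of T.~Finis and E.~Lapid \cite{FL}, the group $K$ lies in an order of large index in a fixed algebra.
\item[$\bullet$] \textbf{Returns.} The short vectors of this order span a proper subalgebra, which cuts out a subgroup $\bH$. We show that $\bH$ accounts for the returns along its entire adelic orbit. Orders and subalgebras are used in a similar way in \cite{SV,Saha,Toma1}, and the choice of scale follows \cite{BMa}.
\item[$\bullet$] \textbf{Dispersion.} At many primes, Theorem \ref{th:kernel} shows that the Hecke neighbours of this orbit carry as much mass as the orbit itself, up to a constant. These neighbours hardly overlap, so the mass is small. Dispersing mass by Hecke operators is the method of Rudnick--Sarnak and Bourgain--Lindenstrauss; see \cite{SV}.
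\end{itemize}
Our exponents are not explicit, and our constants depend on $\bG$. In both respects several of the works cited above are stronger in the cases they cover. We do not treat non-compact quotients.

Section \ref{s:analysis} recalls spherical analysis, and Section \ref{s:waves} studies waves. Theorem \ref{th:kernel} is proved in Section \ref{s:kernel}, and Theorem \ref{th:mass} and its corollary in Section \ref{s:applications}. The appendix proves the bound on unitary parameters that we need. Throughout, $f\ll g$ means $|f|\leqslant Cg$ for some constant $C$.

\section{Spherical harmonic analysis on affine buildings}\label{s:analysis}

\subsection{Macdonald functions}
In this subsection $G_p$ is split, connected and reductive, and $K_p$ has volume one. Let $\Lambda$ be the cocharacter lattice, $\Phi\supset\Phi^+\supset\Delta$ the sets of roots, positive roots and simple roots, and $W$ the Weyl group with longest element $w_0$. Let $\rho$ be half the sum of the positive roots, $\Lambda^+$ the dominant cone and $\preceq$ the dominance order. The kernels
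\[
\tau_\nu=p^{-\sprod\rho\nu}\,\mathbf 1_{K_p\nu(p)K_p},\qquad\nu\in\Lambda^+,
\]
are multiples of the averaging operators on the vertices $G_p/K_p$ of the building. They form a basis of the Hecke algebra, with unit $\tau_0$. The involution $k^\star(g)=\overline{k(g^{-1})}$ sends $\tau_\nu$ to $\tau_{\nu^\star}$, where $\nu^\star=-w_0\nu$.

The characters $k\mapsto\widehat k(z)$ of this algebra are indexed by the \emph{parameters} $z\in\Hom(\Lambda,\CC^\times)$ modulo $W$. We write $z^\nu$ for $z(\nu)$, and call $z$ \emph{dominant} if $|z^{\alpha^\vee}|\geqslant1$ for all $\alpha\in\Delta$. Macdonald's formula \cite{Macdonald,Kato} gives
\begin{equation}\label{eq:mac}
\widehat{\tau_\nu}(z)=\sum_{\mu\in\Lambda^+,\ \mu\preceq\nu}c_{\nu,\mu}(p^{-1})\sum_{\omega\in W\mu}z^\omega .
\end{equation}
The $c_{\nu,\mu}$ are polynomials depending only on the root datum, $c_{\nu,\nu}=1$, and $c_{\nu,\mu}(0)$ is the multiplicity of the weight $\mu$ in the irreducible representation of the dual group with highest weight $\nu$. Hence, for dominant $z$ and with constants independent of $p$ and $z$,
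\begin{equation}\label{eq:basic}
\widehat{\tau_\nu}(z)\ll_\nu|z^\nu|,\qquad\tau_\nu*\tau_\nu^\star=\sum_{\mu\preceq\nu+\nu^\star}O_\nu(1)\,\tau_\mu .
\end{equation}

A parameter is \emph{unitary} if its spherical function is positive definite. It is then Hermitian: $\bar z^{-1}\in Wz$, or equivalently $\widehat{k^\star}(z)=\overline{\widehat k(z)}$ for all $k$.

\begin{lemma}\label{lem:fpp}
If $z$ is unitary and dominant, then $|z^{\alpha^\vee}|\leqslant p$ for all $\alpha\in\Delta$, and $|z^\omega|=1$ for all $\omega\in\Lambda$ orthogonal to $\Delta$.
\end{lemma}

The second assertion follows from the Hermitian property. The first is the spherical case of the ``fundamental parallelepiped'' bound, see \cite{JLLM,Ciubotaru}. We include a proof in Appendix \ref{app}.

\subsection{Restriction to a subgroup}
Consider a standard pair, and mark the objects attached to $H_p$ with the letter $H$. The sublattice $\Lambda_H\subset\Lambda$ is saturated, and we give $H_p\cap K_p$ volume one. Put $\|\mu\|=\max_{w\in W}\sprod\rho{w\mu}$. This is a $W$-invariant norm, as the larger group is semisimple. Comparing the two Cartan decompositions, we obtain
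\begin{equation}\label{eq:restriction}
m_\zeta(\tau_\nu)=\sum_{\mu\in\Lambda_H^+\cap W\nu}p^{\sprod{\rho_H}\mu-\|\mu\|}\ \widehat{\tau^H_\mu}(\zeta).
\end{equation}
The functional $m_\zeta$ is linear, but in general not multiplicative. We have $m_\zeta(\tau_0)=1$, and $m_\zeta(k^\star)=\overline{m_\zeta(k)}$ when $\zeta$ is unitary.

\section{Multitemporal waves}\label{s:waves}

On the Fourier side, the wave equation of \cite[Section 2]{ART} at the parameter $a$ amounts to
\begin{equation}\label{eq:wave}
\sum_{\omega\in W\mu}u(\nu+\omega)=\Bigl(\sum_{\omega\in W\mu}a^\omega\Bigr)u(\nu)\qquad\text{for all }\mu,\nu\in\Lambda .
\end{equation}
We shall superpose solutions of several such systems. We therefore call a function on a lattice a \emph{wave} if its translates span a finite-dimensional space, and we call this dimension its \emph{rank}. Waves are stable under sums, multiplication by characters, and pull-back by homomorphisms of lattices. They can be run backwards in time.

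\begin{lemma}\label{lem:reverse}
If $u$ is a wave and $u(\nu+j\mu)=0$ for all large $j$, then $u(\nu)=0$. In particular, a wave on $\Lambda$ is zero if it vanishes at all regular dominant elements outside finitely many proper subspaces.
\end{lemma}

\begin{proof}
Translation by $\mu$ is an invertible operator $S$ on the span of the translates of $u$. So the identity is a polynomial in $S$ divisible by any prescribed power of $S$. For the second assertion take $\mu$ regular, dominant and outside the subspaces. For any $\nu$, the element $\nu+j\mu$ has the same properties when $j$ is large.
\end{proof}

For $J\subset\Delta$, let $\Phi_J$ and $W_J$ be the corresponding root system and Weyl group. Let $\rho_J^\vee$ be half the sum of its positive coroots, and put $w\cdot\nu=w(\nu+\rho_J^\vee)-\rho_J^\vee$. For every $\nu\in\Lambda$, the Weyl quotient
\[
\chi^J_\nu(a)=\prod_{\alpha\in\Phi_J^+}(1-a^{-\alpha^\vee})^{-1}\sum_{w\in W_J}\det(w)\,a^{w\cdot\nu}
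\]
is a Laurent polynomial in $a$. As a function of $\nu$ it solves \eqref{eq:wave} for the group $W_J$. It is a wave of rank at most $|W_J|$: this is clear for generic $a$, and the condition is closed. Moreover
\begin{equation}\label{eq:chi}
\chi^J_0=1,\qquad\chi^J_{w\cdot\nu}=\det(w)\chi^J_\nu\quad(w\in W_J),\qquad\chi^J_{\nu+\omega}(a)=a^\omega\chi^J_\nu(a)\quad(\omega\perp J).
\end{equation}

\begin{lemma}\label{lem:limit}
Consider a sequence of primes $p\to\infty$ and of dominant parameters $z$ such that $z^{-\alpha^\vee}\to y_\alpha$ for all $\alpha\in\Delta$. Let $J=\{\alpha:y_\alpha\neq0\}$, and choose a parameter $a$ with $a^{-\alpha^\vee}=y_\alpha$ for $\alpha\in J$. Then $z^{-\nu}\widehat{\tau_\nu}(z)\to a^{-\nu}\chi_\nu^J(a)$ for every $\nu\in\Lambda^+$.
\end{lemma}

\begin{proof}
By \eqref{eq:mac}, $z^{-\nu}\widehat{\tau_\nu}(z)$ is a polynomial in $p^{-1}$ and the $z^{-\alpha^\vee}$. In the limit only the weights in $\nu-\sum_{\alpha\in J}\ZZ_{\geqslant0}\,\alpha^\vee$ survive. The corresponding weight spaces form the irreducible representation with highest weight $\nu$ of the Levi subgroup attached to $J$ in the dual group. Now apply Weyl's character formula.
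\end{proof}

The next lemma shows that the wave almost determines $J$.

\begin{lemma}\label{lem:rank}
Let $J'\subset J\subset\Delta$, and suppose that $\chi^J_\nu(a)=b^\nu\chi^{J'}_\nu(a')$ for some parameters $a,a',b$ and all $\nu\in\Lambda$. Let $I$ be a connected component of $J$ which is not contained in $J'$. Then $I$ is of type $A$, and exactly one of its roots lies outside $J'$.
\end{lemma}

\begin{proof}
Let $L_0\subset L_1$ be the coroot lattice and the coweight lattice of $\Phi_I$, and let $f=[L_1:L_0]$. Pick $\alpha\in I\setminus J'$, and let $\omega\in L_0$ be a positive multiple of the fundamental coweight of $\Phi_I$ attached to $\alpha$. Define $u$ on $L_1$ by $u(\nu+\rho_I^\vee)=\chi^J_\nu(a)$ for $\nu\in L_0$, and by zero on the other cosets of $L_0$.

By \eqref{eq:chi}, $u$ is non-zero and anti-invariant under $W_I$. Since $\omega\perp J'$, it is an eigenfunction of translation by $\omega$, hence of translation by every element of $W_I\omega$. These elements generate a subgroup of finite index in $L_1$. Therefore $u$ is a finite linear combination of characters of $L_1$.

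On $L_0$ the wave $\chi^{J'}_\nu(a')=\chi_\nu^{J'\cap I}(a')$ has rank at most $|W_{J'\cap I}|$, and each character of $L_0$ has $f$ extensions to $L_1$. So at most $f\,|W_{J'\cap I}|$ characters occur in $u$. They are permuted by $W_I$, and by anti-invariance none of them is fixed by a reflection. The stabilizer of a character of $L_1$ is generated by reflections, by Steinberg's theorem on centralizers in simply connected groups \cite{Steinberg}. Thus $W_I$ permutes them freely, and
\[
f\geqslant[W_I:W_{J'\cap I}]\geqslant[W_I:W_{I\setminus\{\alpha\}}]=|W_I\omega|\geqslant|I|+1.
\]
The last inequality holds because $W_I\omega$ spans $L_0\otimes\QQ$ and has sum zero. Now $f=|I|+1$ in type $A$, and $f\leqslant|I|$ in all other types. So $I$ is of type $A$, equality holds throughout, and $J'\cap I=I\setminus\{\alpha\}$.
\end{proof}

\section{Kernel construction}\label{s:kernel}

In this section we prove Theorem \ref{th:kernel}. The kernel will be one of the operators
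\begin{equation}\label{eq:kernel}
k_\nu=\frac{\tau_\nu-m_\zeta(\tau_\nu)\,\tau_0}{\widehat{\tau_\nu}(z)-m_\zeta(\tau_\nu)} .
\end{equation}
Whenever the denominator is non-zero, we have $\widehat{k_\nu}(z)=1$, $m_\zeta(k_\nu)=0$ and
\begin{equation}\label{eq:variance}
m_\zeta(k_\nu*k_\nu^\star)=\frac{m_\zeta(\tau_\nu*\tau_\nu^\star)-|m_\zeta(\tau_\nu)|^2}{|\widehat{\tau_\nu}(z)-m_\zeta(\tau_\nu)|^2}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{th:kernel}]
Suppose that the statement fails for some type. Then for each $D=1,2,\dots$ there are a prime $p\geqslant D$ and unitary parameters $z,\zeta$ for which no kernel satisfies (i)--(iii). All limits below are taken along this sequence, and we pass to subsequences freely. Implied constants may depend on the coweights involved, but not on $D$.

We take $z$ and $\zeta$ dominant for their respective groups. By Lemma \ref{lem:limit} we may assume that, for $\nu\in\Lambda^+$ and $\mu\in\Lambda_H^+$,
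\[
z^{-\nu}\widehat{\tau_\nu}(z)\to u(\nu)=a^{-\nu}\chi_\nu^J(a),\qquad
\zeta^{-\mu}\widehat{\tau^H_\mu}(\zeta)\to u_H(\mu)=(a')^{-\mu}\chi_\mu^{J'}(a').
\]
Here $J\subset\Delta$ consists of the $\alpha$ for which $|z^{\alpha^\vee}|$ stays bounded, and $J'\subset\Delta_H$ is defined likewise from $\zeta$. Both $u$ and $u_H$ are waves, and $u(0)=u_H(0)=1$.

Put
\[
Z(\nu)=\max_{w\in W}|z^{w\nu}|\quad(\nu\in\Lambda),\qquad F(\mu)=p^{\sprod{\rho_H}\mu-\|\mu\|}|\zeta^\mu|\quad(\mu\in\Lambda_H^+).
\]
Let $R\geqslant1$ be the least number such that $F(\mu)\leqslant Z(\mu)R^{\|\mu\|}$ for all $\mu\in\Lambda_H^+$. The Weyl chambers of $\Phi$ cut the dominant cone of $H$ into finitely many pointed rational cones, and $\log F$, $\log Z$ and $\|\cdot\|$ are linear on each. So $R$ exists, and if $R>1$ then equality holds at some $\mu_0\neq0$ taken from a fixed finite set of generators of extreme rays.

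Set $M(\nu)=Z(\nu)R^{\|\nu\|}$. The function $\log M$ is convex, positively homogeneous and $W$-invariant. It is even, because $z$ is Hermitian. In particular $M(\mu)\leqslant M(\nu+\nu^\star)\leqslant M(\nu)^2$ for dominant $\mu\preceq\nu+\nu^\star$. Hence \eqref{eq:basic} and \eqref{eq:restriction} give
\[
m_\zeta(\tau_\nu)\ll M(\nu),\qquad m_\zeta(\tau_\nu*\tau_\nu^\star)\ll M(\nu)^2 .
\]
For fixed $\nu$ and large $D$, the kernel \eqref{eq:kernel} is either undefined or violates the inequality in (iii). By \eqref{eq:variance} we conclude that
\begin{equation}\label{eq:fail}
\widehat{\tau_\nu}(z)-m_\zeta(\tau_\nu)=o(M(\nu))\qquad\text{for every }\nu\in\Lambda^+ .
\end{equation}
We derive a contradiction in three steps.

\smallskip\noindent
\emph{Step 1: $R$ is bounded.} Otherwise we may assume that $R\to\infty$ and that $\mu_0$ is constant. Let $\nu$ be the dominant element of $W\mu_0$. For $j\geqslant1$ we have $M(j\nu)=F(\mu_0)^j$ and $\widehat{\tau_{j\nu}}(z)\ll Z(j\nu)=o(M(j\nu))$. So \eqref{eq:fail} gives $m_\zeta(\tau_{j\nu})/F(\mu_0)^j\to0$.

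For $\mu\in\Lambda_H^+\cap W\nu$ we have $F(\mu)\leqslant M(\mu)=F(\mu_0)$. We may therefore assume that
\[
c_\mu=\lim\ p^{\sprod{\rho_H}\mu-\|\mu\|}\zeta^\mu/F(\mu_0)
\]
exists, and $|c_{\mu_0}|=1$. Letting $D\to\infty$ in \eqref{eq:restriction}, we obtain
\[
\sum_{\mu:\ c_\mu\neq0}c_\mu^{\,j}\,u_H(j\mu)=0\qquad\text{for all }j\geqslant1 .
\]
The left-hand side is a wave in $j\in\ZZ$, so it vanishes at $j=0$ by Lemma \ref{lem:reverse}. But its value there is the number of terms, which is positive. This is a contradiction.

\smallskip\noindent
\emph{Step 2: a single Weyl group element dominates.} Since $R$ is bounded, \eqref{eq:fail} now reads
\begin{equation}\label{eq:match}
z^{-\nu}m_\zeta(\tau_\nu)\to u(\nu)\qquad\text{for every }\nu\in\Lambda^+ .
\end{equation}
If $\Lambda_H\neq\Lambda$, the left-hand side vanishes outside finitely many proper subspaces. Then $u=0$ by Lemma \ref{lem:reverse}, contrary to $u(0)=1$. So $\Lambda_H=\Lambda$, that is $T_H=T$, and $\Phi_H\subset\Phi$.

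Let $W^H=\{w\in W:w\Lambda^+\subset\Lambda_H^+\}$. For regular dominant $\nu$, the sum \eqref{eq:restriction} runs over the distinct elements $w\nu$ with $w\in W^H$. For each such $w$ consider the character
\[
\nu\longmapsto p^{\sprod{\rho_H}{w\nu}-\sprod\rho\nu}\,\zeta^{w\nu}z^{-\nu}
\]
of $\Lambda$. On $\Lambda^+$ its modulus is $F(w\nu)/Z(\nu)\leqslant R^{\|\nu\|}$. So we may assume that it converges on $\Lambda^+$ to a multiplicative function $b_w$.

If $b_w(\nu_1)=0$ for some $\nu_1\in\Lambda^+$, then $b_w$ vanishes at every regular dominant $\nu$, because $j\nu-\nu_1\in\Lambda^+$ for large $j$. Otherwise the convergence holds on all of $\Lambda$, and $b_w$ is a character. Let $W'$ be the set of $w$ of this second kind. By \eqref{eq:match},
\[
u(\nu)=\sum_{w\in W'}b_w(\nu)\,u_H(w\nu)
\]
for regular dominant $\nu$. By Lemma \ref{lem:reverse} this holds for all $\nu\in\Lambda$. Taking $\nu=0$ we find $|W'|=1$.

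After moving $\Phi^+$ and $z$ by the unique element of $W'$, we may assume that $W'=\{1\}$. Then $\Phi_H^+\subset\Phi^+$, and for all $\nu\in\Lambda$ we have
\begin{equation}\label{eq:relation}
|\zeta^\nu|\asymp p^{\sprod{\rho-\rho_H}\nu}|z^\nu|,\qquad u(\nu)=b_1(\nu)\,u_H(\nu).
\end{equation}

\smallskip\noindent
\emph{Step 3: unitarity of $\zeta$.} Suppose first that $\Delta_H\subset\Delta$. This inclusion is strict, as the subgroup is proper. Choose a non-zero $\omega\in\Lambda^+$ orthogonal to $\Delta_H$. Then \eqref{eq:relation} gives $|\zeta^\omega|\gg p^{\sprod\rho\omega}\to\infty$, which contradicts Lemma \ref{lem:fpp}.

So some $\beta\in\Delta_H$ is not simple in $\Phi$. Let $\height$ denote the height of coroots with respect to $\Delta$. For every $\gamma\in\Delta_H$, \eqref{eq:relation} gives
\begin{equation}\label{eq:heights}
|\zeta^{\gamma^\vee}|\asymp p^{\height(\gamma^\vee)-1}|z^{\gamma^\vee}|,\qquad\text{where }|z^{\gamma^\vee}|\geqslant1 .
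\end{equation}
For $\gamma\in J'$ the left-hand side is bounded, so $\gamma\in\Delta$ and $\gamma\in J$. Thus $J'\subset J$, and by \eqref{eq:relation} Lemma \ref{lem:rank} applies.

For $\gamma=\beta$ the left-hand side of \eqref{eq:heights} is at most $p$, by Lemma \ref{lem:fpp}. Hence $\height(\beta^\vee)=2$ and $|z^{\beta^\vee}|$ is bounded. In other words, $\beta^\vee=\alpha_1^\vee+\alpha_2^\vee$ with adjacent roots $\alpha_1,\alpha_2\in J$. They do not both belong to $\Phi_H$, since $\beta$ is simple there; say $\alpha_1\notin\Phi_H$. In particular $\alpha_1\notin J'$. By Lemma \ref{lem:rank}, the component of $J$ containing both roots is of type $A$, and $\alpha_2\in J'\subset\Phi_H$. But then $\alpha_1=s_{\alpha_2}\beta\in\Phi_H$. This contradiction completes the proof.
\end{proof}

\section{Applications}\label{s:applications}

We return to the setting of Theorem \ref{th:mass}, and we may assume that $N$ is large. The letter $C$ denotes exponents, varying from line to line, which depend only on $\bG$. In particular they do not depend on the exponent $A$ introduced in Subsection \ref{ss:returns}.

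\subsection{From congruence subgroups to orders}
We use the main result of \cite{FL}.

\begin{theorem*}[Approximation principle]
There are $j_0\geqslant1$ and $0<\varepsilon\leqslant1$, depending only on $\bG$, with the following property. For every prime $p$ and every $l\geqslant1$, an open subgroup of $\bG(\ZZ_p)$ of level $p^l$ has a subgroup of index at most $j_0$ whose elements are congruent modulo $p^{\lceil\varepsilon l\rceil}$ to elements of $\mathbf X(\ZZ_p)$, for some proper connected algebraic subgroup $\mathbf X$ of $\bG$ defined over $\QQ_p$.
\end{theorem*}

Let $\mathcal W_1=\ZZ\oplus\ZZ^n\oplus\End(\ZZ^n)$ be the sum of the trivial, standard and conjugation representations, and let $\mathcal W=\mathcal W_1^{\otimes j_0}$. Let $\calE$ be the $\QQ$-algebra spanned by $\bG(\QQ)$ in $\End(\mathcal W_\QQ)$, and let $e=\dim\calE$. We regard $\bG$ as a group of units of $\calE$, and we fix a Euclidean norm on $\calE_\RR$. The order $\calO=\calE\cap\End(\mathcal W)$ satisfies $K_0\subset\widehat\calO$, where $\widehat\calO=\prod_p\calO_p$. Its dual lattice consists of the functions on $\bG$ which are integral combinations of matrix coefficients of $\mathcal W$.

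\begin{lemma}\label{lem:order}
There is an order $\calR\subset\calO$ such that $K\subset\widehat\calR$, $\calR_p=\calO_p$ for $p\nmid N$, and $[\calO:\calR]\gg N^\varepsilon$.
\end{lemma}

\begin{proof}
Let $p^l$ be the exact power of $p$ dividing $N$, with $l\geqslant1$. Let $\calR_p$ be the $\ZZ_p$-span of $K_p$ and $p^l\calO_p$, which is a ring. Apply the approximation principle to $K_p$, and call the resulting subgroup $K_p'$.

If $\mathbf X$ is normal, it acts trivially on a non-zero ideal of the Lie algebra of $\bG$. Otherwise it preserves its own Lie algebra, while $\bG$ does not. In both cases some non-zero function $f$ on $\bG$, in the $\QQ_p$-span of the coefficients of $\mathcal W_1$, vanishes on $\mathbf X$. We scale $f$ to be primitive in their $\ZZ_p$-span. Put $\tilde f(g)=\prod_if(g_i^{-1}g)$, where the $g_i$ represent $K_p/K_p'$. Then $\tilde f$ is an integral linear form on $\calO_p$. It is divisible by $p^{\lceil\varepsilon l\rceil}$ on $K_p$, hence on $\calR_p$.

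For all but finitely many $p$, a primitive combination of the coefficients of $\mathcal W_1$ stays non-zero in the integral domain $\FF_p[\bG]$. Then $\tilde f$ is primitive, and $[\calO_p:\calR_p]\geqslant p^{\varepsilon l}$. For each remaining $p$, the ring $\QQ_p[\bG]$ is a domain, so by compactness the power of $p$ dividing $\tilde f$ is bounded. Thus $[\calO_p:\calR_p]\gg p^{\varepsilon l}$ there. Multiplying over $p\mid N$ gives the claim.
\end{proof}

Choose a compact set $\Omega=\Omega_\infty\times\Omega_f$ with $\bG(\Ad)=\bG(\QQ)\Omega$. After enlarging $N_0$, we may assume that the elements of $\Omega_f$ are integral at all $p\nmid N_0$. It suffices to treat $x\in\Omega$. Replace $\phi$ by $\phi(\cdot\,x_f)$, conjugate $K$ and $\widehat\calR$ by $x_f$, and replace $U_0$ by $\Omega_\infty U_0$. This reduces us to bounding $\mu_\phi(U_0K)$ in the following situation, where $c$ is a fixed positive integer:
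\begin{equation}\label{eq:setting}
K\subset\widehat\calR,\qquad\calR\subset c^{-1}\calO,\qquad\vol(\calE_\RR/\calR)\gg N^\varepsilon,
\end{equation}
and $K_p=\bG(\ZZ_p)$, $\calR_p=\calO_p$ for $p\nmid N_0N$. Convolving $\phi$ with an approximate identity on $\bG(\RR)$, we may also assume that it is continuous.

\subsection{The subgroup of returns}\label{ss:returns}
Let $A\geqslant3$ be a large constant, to be chosen in terms of $\bG$. For $Y>0$, let $\calA(Y)$ be the $\QQ$-span of the elements of $\calR$ of norm at most $Y$. By \eqref{eq:setting}, $\calA(Y_0)\neq\calE$ for $Y_0=N^{\varepsilon/2e}$. Among the spaces $\calA(Y_0^{A^{-j}})$ with $0\leqslant j\leqslant e$, two consecutive ones must coincide. So there is $X$ with
\begin{equation}\label{eq:gap}
N^{\varepsilon/(2eA^e)}\leqslant X\leqslant N,\qquad\calA:=\calA(X)=\calA(X^A)\neq\calE .
\end{equation}
The product of two elements of norm at most $X$ has norm $O(X^2)$. Hence $\calA$ is a subalgebra, and it contains $1$.

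Put $\widetilde\bH=\bG\cap\calA$, and let $\bH$ be its identity component. This is a proper subgroup, because $\bG$ spans $\calE$. Since $\bG$ is anisotropic, $\bH$ has no non-trivial rational unipotent element and no non-trivial split torus. So $\bH$ is reductive, it has no non-trivial character defined over $\QQ$, and $[\bH]$ is compact.

The choice of $X$ controls the returns near the identity only. The next lemma extends this control to the whole orbit of $\bH(\Ad)$.

\begin{lemma}\label{lem:returns}
Let $\gamma\in\bG(\QQ)$, $h,h'\in\bH(\Ad)$ and $Y\geqslant1$. Suppose that $b=h^{-1}\gamma h'$ satisfies $|b_\infty|\leqslant Y$ and $\ell b_f\in\widehat\calR$ for some positive integer $\ell\leqslant Y$. If $(XY)^{3e^2}\leqslant X^A$, then $\gamma\in\widetilde\bH(\QQ)$.
\end{lemma}

\begin{proof}
For an $\calA$-sub-bimodule $\calM$ of $\calE$, consider the lattice
\[
\calM_{h,h'}=\bigl\{h_\infty^{-1}vh'_\infty:\ v\in\calM,\ h_f^{-1}vh_f'\in\widehat\calR\bigr\}\subset\calM_\RR .
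\]
The determinant of $v\mapsto h^{-1}vh'$ on $\calM$ is a rational character of $\bH\times\bH$, hence trivial. So the covolume of $\calM_{h,h'}$ does not depend on $h$ and $h'$.

In particular $\calA_{h,h}$ has covolume at most $X^e$. Writing $h\in\bG(\QQ)\Omega$ and using \eqref{eq:setting}, we see that the non-zero vectors of $\calE_{h,h}$ have norm $\gg1$. By Minkowski's second theorem, $\calA_{h,h}$ contains a basis of $\calA_\RR$ made of vectors of norm $O(X^e)$. The same holds for $\calA_{h',h'}$.

Now take $\calM=\calA\gamma\calA$. The lattice $\calM_{h,h'}$ contains $\calA_{h,h}\cdot\ell b_\infty\cdot\calA_{h',h'}$, and therefore a basis of $\calM_\RR$ made of vectors of norm $O(X^{2e}Y^2)$. So its covolume is $O(X^{2e^2}Y^{2e})$, and the same is true of $\calM_{1,1}=\calM\cap\calR$. All successive minima of the latter lattice are $\gg1$. Hence they are all $O(X^{2e^2}Y^{2e})$, and so at most $X^A$. By \eqref{eq:gap} we get $\gamma\in\calM\subset\calA$.
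\end{proof}

\subsection{Split primes}

\begin{lemma}\label{lem:primes}
The index $[\widetilde\bH:\bH]$ is bounded in terms of $\bG$. There is a set $\mathcal P$ of at least $X$ primes $\log X\leqslant p\leqslant X^C$, not dividing $N_0N$, at which $(\bG,\bH)$ is a standard pair with compact subgroup $K_p$. Its type belongs to a finite set depending only on $\bG$.
\end{lemma}

\begin{proof}
The group $\widetilde\bH$ is the stabilizer of $\calA$ for the action of $\bG$, by left multiplication, on a Grassmannian of $\calE$. In characteristic zero, the Levi subgroups of the stabilizers of an algebraic action fall into finitely many conjugacy classes \cite{Richardson}. As $\widetilde\bH$ is reductive, this bounds its number of components. It also shows that $\bH$ is conjugate over $\overline\QQ$ to one of finitely many fixed $\QQ$-subgroups $\bH_i$. Fix a Galois number field $E\neq\QQ$ over which $\bG$ and all the $\bH_i$ split, together with compatible split maximal tori. At all large primes split in $E$, the pair $(\bG,\bH_i)$ is then standard of a fixed type.

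We need a conjugating element of small height. The Lie algebra $\mathfrak h=\mathfrak g\cap\calA$ is a rational point of height at most $X^C$ in the $\bG$-orbit of $\mathfrak h_i$ in a Grassmannian. By Noetherian induction, this orbit is a finite union of affine $\QQ$-subvarieties, each of which is the image, under the orbit map, of a subvariety of $\bG$ which is finite over it. On such a subvariety the matrix entries are roots of monic polynomials whose coefficients are regular functions on the base. Hence $\bH=g\bH_ig^{-1}$, where the entries of $g$ are roots of a polynomial $f\in\ZZ[t]$ of bounded degree with coefficients at most $X^C$.

Let $E'$ be the splitting field of $f$ over $E$. It is Galois over $\QQ$, of bounded degree $d'\geqslant2$. It is generated by an algebraic integer whose minimal polynomial $q$ has coefficients at most $X^C$. Suppose that a large prime $p$ divides a value of $q$, but neither the discriminant of $q$ nor the leading coefficient of $f$. Then $p$ splits completely in $E'$, and $g\in\bG(\ZZ_p)$ under any embedding of $E'$ in $\QQ_p$. So $(\bG,\bH)$ is standard at $p$, of the same type as $(\bG,\bH_i)$.

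We count these primes by the classical argument of Chebyshev and Nagell. Let $B=\lceil X^{8d'}\rceil$, and let $s$ be the number of prime factors of $\Pi=\prod_{j=1}^B|q(j)|$. As $|q|$ takes each value at most $2d'$ times, $\log\Pi\geqslant B\log B-O(B)$. Given $p$ and a root $\vartheta\in\overline\QQ_p$ of $q$, let $j_1\leqslant B$ maximize $v_p(j-\vartheta)$. Then $v_p(j-\vartheta)\leqslant v_p(j-j_1)$ for all $j\leqslant B$, and $v_p(j_1-\vartheta)\leqslant v_p(q(j_1))$. It follows that
\[
v_p(\Pi)\log p\leqslant d'B\frac{\log p}{p-1}+O(\log B).
\]
Summing over $p\mid\Pi$ and using Mertens' estimate, we get
\[
B\log B\leqslant2d'B\log s+O(B+s\log B).
\]
This forces $s\geqslant B^{1/4d'}\geqslant X^2$. All these primes are at most $X^C$. We discard those below $\log X$ and those dividing $N_0N$, the discriminant of $q$ or the leading coefficient of $f$. By \eqref{eq:gap} they number $O_A(\log X)$.
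\end{proof}

\subsection{Proof of Theorem \ref{th:mass}}
Let $D$ be a constant for which Theorem \ref{th:kernel} holds for all the types in Lemma \ref{lem:primes}. As $N$ is large, $p\geqslant D$ for all $p\in\mathcal P$. For such $p$, let $\mathcal S_p$ be a set of representatives of the double cosets $H_pgK_p\neq H_pK_p$ which meet some $K_p\nu(p)K_p$ with $\|\nu\|\leqslant D$. We choose the representatives inside the latter sets.

Fix a compact symmetric neighbourhood $U_1$ of $1$ in $\bG(\RR)$, and put $U=U_1(U_0\cup\{1\})$. Normalize the Haar measure on $\bH(\Ad)$ so that $\bH(\RR)\cap UU^{-1}$ and $\bH(\Ad_f)\cap K$ have volume one. For $g\in\bG(\Ad_f)$ put $v_g=\vol(\bH(\Ad_f)\cap gKg^{-1})$ and
\[
\calI(g)=\frac1{v_g}\int_{UK}\int_{[\bH]}|\phi(hgu)|^2\,dh\,du .
\]
By unfolding, $\calI(g)=\int_{[\bG]}|\phi(y)|^2n_g(y)\,dy$, where
\begin{equation}\label{eq:multiplicity}
n_g(y)=\frac1{v_g}\sum_{\gamma\in\bH(\QQ)\backslash\bG(\QQ)}\vol\bigl\{h\in\bH(\Ad):\gamma y\in hgUK\bigr\}.
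\end{equation}

\medskip\noindent
\emph{The mass of the orbit.} If $y\in U_0K$, the set in \eqref{eq:multiplicity} for $g=\gamma=1$ contains $(\bH(\RR)\cap U_1)\times(\bH(\Ad_f)\cap K)$. Choose an open neighbourhood $U_2$ of $1$ with $U_2^{-1}U_2\subset U_1$, and cover $UU^{-1}$ by finitely many left translates of $U_2$. This shows that $\vol(\bH(\RR)\cap U_1)\gg1$, uniformly in $\bH$. Therefore
\begin{equation}\label{eq:lower}
\mu_\phi(U_0K)\ll\calI(1).
\end{equation}

\medskip\noindent
\emph{The neighbours hardly overlap.} We claim that
\begin{equation}\label{eq:upper}
\sum_{p\in\mathcal P}\sum_{g\in\mathcal S_p}\calI(g)\leqslant[\widetilde\bH:\bH]\ll1 .
\end{equation}
Fix $y$ and sum \eqref{eq:multiplicity} over all these $g$. The double cosets $\bH(\Ad_f)gK$ are pairwise distinct, so a given $\gamma$ contributes for at most one $g$. Its contribution is at most $1$, because the set measured in \eqref{eq:multiplicity} lies in a left translate of $(\bH(\RR)\cap UU^{-1})\times(\bH(\Ad_f)\cap gKg^{-1})$.

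Suppose that both $\gamma$ and $\gamma'$ contribute, say $\gamma y\in hgUK$ and $\gamma'y\in h'g'UK$. Then
\[
h^{-1}(\gamma\gamma'^{-1})h'\in UU^{-1}\times gKg'^{-1}.
\]
The elements $g$ and $g'^{-1}$ have denominators at most $X^C$ in $\calO$, at primes where $\calR_p=\calO_p$. So Lemma \ref{lem:returns} applies with $Y=X^C$, once $A$ is large enough in terms of $\bG$. We fix such an $A$. Then $\gamma\gamma'^{-1}\in\widetilde\bH(\QQ)$. Thus at most $[\widetilde\bH:\bH]$ cosets contribute, which proves \eqref{eq:upper}.

\medskip\noindent
\emph{The neighbours carry mass.} We claim that
\begin{equation}\label{eq:leak}
\calI(1)\leqslant D\sum_{g\in\mathcal S_p}\calI(g)\qquad\text{for every }p\in\mathcal P .
\end{equation}
Consider the functions $\psi$ on $[\bH]\times G_p/K_p$ such that $\psi(hh_p,g)=\psi(h,h_pg)$ for all $h_p\in H_p$, with the norm
\[
\|\psi\|^2=\sum_{g\in H_p\backslash G_p/K_p}\frac1{v_g}\int_{[\bH]}|\psi(h,g)|^2\,dh .
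\]
Those of finite norm are the $K_p$-fixed vectors of the unitary representation of $G_p$ induced from $L^2([\bH])$. So $(k\psi)(h,g)=\int k(s)\psi(h,gs)\,ds$ defines a $\star$-representation of the Hecke algebra on them.

Since $[\bH]$ is compact, the $(H_p\cap K_p)$-fixed vectors in $L^2([\bH])$ have an orthonormal basis $(e_i)$ of eigenfunctions of the Hecke algebra of $H_p$. Their parameters $\zeta_i$ are unitary. Let $\delta_i$ be the function supported on $[\bH]\times H_pK_p$ with $\delta_i(\cdot,1)=e_i$. For every kernel $k$,
\begin{equation}\label{eq:core}
(k\delta_i)(\cdot,1)=m_{\zeta_i}(k)\,e_i .
\end{equation}

The parameter $z$ of $\phi$ at $p$ is unitary. Let $k_i$ be the kernel given by Theorem \ref{th:kernel} for $z$ and $\zeta_i$, and put $\psi_i=k_i^\star\delta_i$. By \eqref{eq:core} and (iii), $\psi_i$ vanishes on $H_pK_p$. So by (i) it is supported on the double cosets represented by $\mathcal S_p$. Also by \eqref{eq:core},
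\[
\langle\psi_i,\psi_j\rangle=m_{\zeta_i}(k_j*k_i^\star)\,\langle e_i,e_j\rangle .
\]
Thus the $\psi_i$ are pairwise orthogonal, and $\|\psi_i\|^2\leqslant D$.

Fix $u\in U$ and put $\Psi(h,g)=\phi(hgu)$. This function satisfies $k\Psi=\widehat k(z)\Psi$ for every kernel $k$, and it can be paired with any function supported on finitely many double cosets. By (ii),
\[
\langle\Psi,\psi_i\rangle=\langle k_i\Psi,\delta_i\rangle=\langle\Psi(\cdot,1),e_i\rangle .
\]
Parseval's identity and Bessel's inequality now give
\[
\int_{[\bH]}|\phi(hu)|^2\,dh=\sum_i|\langle\Psi,\psi_i\rangle|^2\leqslant D\sum_{g\in\mathcal S_p}\frac1{v_g}\int_{[\bH]}|\phi(hgu)|^2\,dh .
\]
Integrating over $u$, we obtain \eqref{eq:leak}.

\medskip\noindent
\emph{Conclusion.} Sum \eqref{eq:leak} over $p\in\mathcal P$, and combine the result with \eqref{eq:lower} and \eqref{eq:upper}. By Lemma \ref{lem:primes} and \eqref{eq:gap},
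\[
\mu_\phi(U_0K)\ll|\mathcal P|^{-1}\leqslant X^{-1}\leqslant N^{-\delta},\qquad\text{with }\delta=\varepsilon/(2eA^e).
\]
This proves Theorem \ref{th:mass}.\qed

\subsection{Proof of Corollary \ref{cor:sup}}
We recall the local bound in the form given in \cite[Section 3.1]{Marshall}; see also \cite{Sarnak}. There is a function $f$ on $\bG(\RR)$, supported in a fixed compact set $U_0$, which acts on $\phi$ by a scalar of modulus at least $1$ and satisfies $\|f\|_2^2\ll(1+\lambda)^{(d-r)/2}$. By the Cauchy--Schwarz inequality and the $K$-invariance of $\phi$,
\[
|\phi(x)|^2\leqslant\|f\|_2^2\int_{U_0}|\phi(xu)|^2\,du\ll\|f\|_2^2\ V\int_{U_0K}|\phi(xu)|^2\,du .
\]
As $[\bG]$ is compact, the map $u\mapsto xu$ from $U_0K_0$ to $[\bG]$ has fibres of bounded size, uniformly in $x$. So the last integral is $O(\mu_\phi(xU_0K))=O(N^{-\delta})$. Since $V\leqslant N^{n^2}$, the corollary holds with $\delta'=\delta/(2n^2)$.\qed

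\appendix
\section{A bound for unitary parameters}\label{app}

We prove the first assertion of Lemma \ref{lem:fpp} by the standard method of deforming an irreducible induced representation. For the geometric lemma and the two adjunction theorems we refer to \cite{Renard}.

Let $z$ be unitary and dominant, and suppose that $I=\{\alpha\in\Delta:|z^{\alpha^\vee}|\leqslant p\}$ is not all of $\Delta$. Let $\varpi$ be half the sum of the positive roots outside $\Phi_I$, and put $z_s^\nu=z^\nu p^{s\sprod\varpi\nu}$ for $s\geqslant0$. Then $|z_s^{\gamma^\vee}|>p$ for every positive root $\gamma\notin\Phi_I$, and the stabilizer of $|z_s|$ in $W$ lies in $W_I$.

Write $\bar z^{-1}=wz$ with $w\in W$. As $|z|$ is dominant, $w_0|z|=|z|^{-1}$. So $-w_0$ preserves $I$, and $w_0w$ fixes $|z|$, hence lies in $W_I$. It follows that $w\varpi=-\varpi$. Thus every $z_s$ is Hermitian.

Let $Q$ be the standard parabolic subgroup attached to $I$, and $\overline Q$ its opposite. Let $\sigma_s$ be the irreducible spherical representation of their Levi subgroup with parameter $z_s$; it is an unramified twist of $\sigma_0$. We claim that the normalized induction $\pi_s=\Ind_Q\sigma_s$ is irreducible.

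Embed $\sigma_s$ in a principal series with parameter in $W_Iz_s$. On the corresponding principal series of $G_p$, the standard intertwining operator from $Q$ to $\overline Q$ is a product of rank-one operators attached to the roots $\gamma\notin\Phi_I$. These are regular and invertible, since the parameter takes none of the values $1,p^{\pm1}$ on $\gamma^\vee$ \cite{Casselman}. Hence $\pi_s\simeq\Ind_{\overline Q}\sigma_s$. By Frobenius reciprocity, $\sigma_s$ occurs in the Jacquet module along $Q$ of every non-zero subrepresentation of $\pi_s$. By the second adjunction, it occurs in that of every non-zero quotient. But by the geometric lemma it occurs only once in the Jacquet module of $\pi_s$, because $w'z_s\notin W_Iz_s$ for $w'\notin W_I$. This proves the claim.

Let $K'\subset K_p$ be an open subgroup, and let $\omega_s$ be the spherical function of $\pi_s$. On $C_c(K'\backslash G_p/K_p)$ consider the Hermitian form $(f_1,f_2)\mapsto\int(f_2^\star*f_1)\,\omega_s$. It depends continuously on $s$. By irreducibility its rank is $\dim\pi_s^{K'}$, which is finite and independent of $s$. So the set of $s$ for which it is positive semi-definite is both open and closed, and this set contains $0$.

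Therefore every $\omega_s$ is positive definite, and in particular bounded. By \cite[Theorem 4.7.1]{Macdonald}, $\log_p|z_s|$ then lies in the convex hull of $W\rho$ for all $s\geqslant0$. This is impossible, as $\varpi\neq0$.\qed

\end{document}
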